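\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}

\title[Sharp GWP for the stochastic cubic wave equation]{The sharp range of global well-posedness for the two-dimensional stochastic cubic wave equation}
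\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic nonlinear wave equation; white noise; energy flux; norm inflation.}
\subjclass[2020]{35L71, 60H15}

\begin{document}

\begin{abstract}
We show that the renormalised defocusing cubic wave equation on $\R^2$ or $\T^2$, forced by space-time white noise, is almost surely globally well-posed in $\HH^s_\loc$ for $\frac14<s<1$, and exhibits norm inflation for every $s\le\frac14$. Global well-posedness was previously known for $s>\frac45$. The main tool is a weighted estimate for free waves in which the weight enters only through its energy flux across null planes.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{SNLW}\tag{SNLW}
\begin{cases}
u_{tt}-\Delta u+\wick{u^3}=\mathrm dW,\\
(u,u_t)|_{t=0}=(u_0,u_1)\in\HH^s_\loc:=H^s_\loc\times H^{s-1}_\loc
\end{cases}
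\end{equation}
for real-valued $u$ on $\R\times\R^2$, where $\mathrm dW$ is a space-time white noise. The cube is renormalised as in Gubinelli, Koch and Oh \cite{GKO} and Tolomeo \cite{Tol}. Let
\[
\psi(t)=\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}\dd W(t')
\]
be the stochastic convolution, and let $\wick{\psi^2}$, $\wick{\psi^3}$ be its Wick powers. We say that $u=\psi+v$ solves \eqref{SNLW} if $v$ has initial data $(u_0,u_1)$ and
\begin{equation}\label{veq}
v_{tt}-\Delta v+v^3+3\psi v^2+3\wick{\psi^2}v+\wick{\psi^3}=0
\end{equation}
in the sense of distributions. We look for solutions in the class
\begin{equation}\label{class}
(v,v_t)\in C_t\HH^s_\loc,\qquad v\in L^4_{t,\loc}L^3_{x,\loc}.
\end{equation}
For $s\ge\frac13$, the second condition follows from the first by Sobolev embedding.

\begin{Theorem}\label{main}
Let $\frac14<s<1$. Almost surely, for every $(u_0,u_1)\in\HH^s_\loc(\R^2)$, the equation \eqref{SNLW} has a global solution $u=\psi+v$ satisfying \eqref{class}. Moreover, for every $T>0$,
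\begin{itemize}
\item it is the only solution on $[-T,T]$ satisfying \eqref{class},
\item $(v,v_t)\in C([-T,T];\HH^s_\loc)$ depends continuously on $(u_0,u_1)$.
\end{itemize}
The same holds on $\T^2$, and for the equation $u_{tt}-\Delta u+u^3=0$ without noise.
\end{Theorem}

The restriction $s<1$ only reflects the regularity that the noise allows for $v$, and smoother data are covered by inclusion. The restriction $s>\frac14$ cannot be weakened, even to include the endpoint.

\begin{Theorem}\label{ill}
Let $s\le\frac14$, and let $B\subset\R^2$ be the unit ball. There are deterministic data $(u_{0,k},u_{1,k})\in C_c^\infty(B)^2$ and times $t_k\to0$ such that the corresponding solutions $u_k=\psi+v_k$ satisfy
\[
\norm{(u_{0,k},u_{1,k})}_{\HH^s}\to0,\qquad \norm{v_k(t_k)}_{H^s(B)}\to\infty\quad\text{a.s.}
\]
If $s<\frac14$, one can arrange that $v_k(t_k)$ is a.s.\ unbounded in $\mathcal D'(B)$. The same holds on $\T^2$, and without noise.
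\end{Theorem}

Local well-posedness on $\T^2$ for $s>\frac14$ was proved in \cite{GKO}. Global well-posedness was obtained for $s>\frac45$ by Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} on $\T^2$, and by Tolomeo \cite{Tol} on $\R^2$. The gap between $\frac14$ and $\frac45$ is pointed out in \cite[Section 1.2]{GKOT}, and Theorem \ref{main} closes it. To our knowledge the theorem is new even without noise, where the best result we know of is that of Roy \cite{Roy} for $s>\frac25$ on $\T^2$. For the deterministic equation, norm inflation is known for $s<0$; see \cite{CCT,OOT,FO}. For $0<s<\frac14$, the ill-posedness results of Lindblad and Sogge \cite{LS} concern the focusing sign; see the discussion in \cite{FO}. We do not treat quintic or higher nonlinearities, for which the global problem raised in \cite{GKOT} remains open.

We now describe the proof. As in \cite{Tol}, we cut off the noise in space, solve the localized equation globally, and remove the cutoff by finite speed of propagation. In the spirit of the I-method \cite{CKSTT}, we control the energy $E$ of $w=P_{\le N}v$, which initially has size $N^{2(1-s)}$. The term $\psi v^2$ costs a factor $\log N$ in a Gronwall argument. We deal with this as in \cite{GKOT,Tol}, which build on \cite{BTz}, by choosing a new $N$ after each time step of a fixed length.

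The improvement comes from controlling also the flux of the energy through every null plane. Heuristically, the flux bounds the integral of $|w|^3$ along any light ray by $E$, and hence the integral of $w^2$ by $E^{2/3}$. A wave of frequency $N$ should therefore be almost unaffected by the potential $w^2$ when $E^{2/3}\ll N$, and this is exactly the condition $s>\frac14$. Lemma \ref{key} turns this into an estimate, by means of a plane wave decomposition and one integration by parts along the wave fronts.

The closest precedent for this strategy is the work of Su and Zhao \cite{SZ} on the three-dimensional cubic Schr\"odinger equation. They pair high-frequency mass with low-frequency energy across hyperplanes, use weights of narrow Fourier support, and close by an induction on frequency. They also suggest that such ideas should apply to the three-dimensional wave equation. Dodson \cite{Dod} had combined long-time estimates for the high frequencies with the I-method for radial waves, and related bilinear identities go back to Planchon and Vega \cite{PV}. We use no results from these three papers.

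For Theorem \ref{ill}, we use a wave packet whose cube concentrates on a light ray. Concentration on a ray also underlies Lindblad's counterexample \cite{Lin} for quadratic equations in three dimensions. As in \cite{BT,FO}, we then show that the first nonlinear Picard iterate dominates the solution.

Section 2 contains the probabilistic input and Section 3 the local theory. The a priori estimate is proved in Section 4. Theorems \ref{main} and \ref{ill} are proved in Sections 5 and 6. By time reversal, we only consider $t\ge0$.

\section{The stochastic convolution}

The letters $L,M,N$ denote dyadic numbers $\ge1$. Let $P_{\le M}$ be the multiplier with symbol $\varphi(\xi/M)$, where $\varphi$ is smooth and radial, $\varphi=1$ for $|\xi|\le1$, and $\varphi=0$ for $|\xi|\ge2$. Set $P_1=P_{\le1}$, $P_M=P_{\le M}-P_{\le M/2}$ for $M\ge2$, and $f_M=P_Mf$. For a triple $\Xi=(\Xi_1,\Xi_2,\Xi_3)$ of real distributions on $[0,T]\times\R^2$, let
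\begin{align*}
\norm{\Xi}_\eps&=\sup_M M^{-\eps}\Big(\norm{P_{\le M}\Xi_1}_{L^\infty_{t,x}}+\norm{P_{\le M}\Xi_2}_{L^\infty_t(L^4\cap L^\infty)}+\norm{P_{\le M}\Xi_3}_{L^\infty_tL^2}\Big),\\
K(\Xi)&=\sup_{M\ge4}\,(\log M)^{-1}\norm{P_{\le M}\Xi_1}_{L^2_tL^\infty_x}.
\end{align*}
We call $\Xi$ \emph{admissible} if $\norm\Xi_\eps<\infty$ for every $\eps>0$. The next statement is essentially contained in \cite[Proposition 2.1]{Tol}.

\begin{Proposition}\label{noise}
Let $\rho\in C_c^\infty(\R^2)$, $T>0$, and $\Xi^\rho=(3\rho\psi,\,3\rho\wick{\psi^2},\,\rho\wick{\psi^3})$. Almost surely, $\Xi^\rho$ is admissible and $K(\Xi^\rho)<\infty$. This also holds if $\psi$ is the periodic lift of the stochastic convolution on $\T^2$.
\end{Proposition}

\begin{proof}
By \cite[Proposition 2.1(iv)]{Tol}, or \cite[Proposition 2.1]{GKO} on the torus, we have $\rho\wick{\psi^j}\in C([0,T];W^{-\eps,r})$ a.s.\ for $j\le3$, $\eps>0$ and $2\le r<\infty$. Admissibility follows from Bernstein's inequality.

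For real $f$ supported in $\operatorname{supp}\rho$ and $t\le T$, the variable $\jap{\psi(t),f}$ is a centred Gaussian with variance $\lesssim_{T,\rho}\norm f_{H^{-1}}^2$. Take for $f$ the product of $\rho$ with a translate of the kernel of $P_{\le M}$. This shows that $G_M=P_{\le M}(\rho\psi)$ satisfies $\E|G_M(t,x)|^2\lesssim\jap x^{-4}\log M$ for $M\ge4$. Hence
\[
\E\norm{G_M}_{L^p_{t,x}}^p\le(Cp\log M)^{p/2},\qquad p\ge2.
\]
Choose $p=\log_2M$. By Chebyshev's inequality, $\norm{G_M}_{L^p_{t,x}}\le C'\log M$ outside an event of probability $1/M$. By Bernstein's inequality, $\norm{G_M}_{L^2_tL^\infty_x}\lesssim_T M^{2/p}\norm{G_M}_{L^p_{t,x}}$, and $M^{2/p}=4$. The Borel--Cantelli lemma gives $K(\Xi^\rho)<\infty$.
\end{proof}

The rest of the paper is deterministic.

\section{Local well-posedness for the localized equation}

Let $\Xi$ be admissible, and let $J=[t_0,t_1]\subset[0,T]$ have length at most $1$. Space-time norms are taken over $J\times\R^2$. Write $\vec v=(v,v_t)$ and
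\begin{gather*}
S(t)(u_0,u_1)=\cos(t|\nabla|)u_0+\frac{\sin(t|\nabla|)}{|\nabla|}u_1,\qquad
\I F(t)=\int_{t_0}^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}F(t')\dd t',\\
\NN(v)=v^3+\Xi_1v^2+\Xi_2v+\Xi_3.
\end{gather*}
We study the equation
\begin{equation}\label{LSNLW}\tag{LSNLW}
v=S(t-t_0)(u_0,u_1)-\I\NN(v).
\end{equation}
For $f,g\in H^a$ with $a>0$, the products $\Xi_1fg$ and $\Xi_2f$ are defined by duality, for instance $\jap{\Xi_1fg,\phi}=\jap{\Xi_1,fg\phi}$. They are local, and can be computed by expanding $f$ and $g$ dyadically. If $\hat F$ is supported in $|\xi|\lesssim L$, then in $P_M(\Xi_jF)$ we may replace $\Xi_j$ by $P_{\le C\max(M,L)}\Xi_j$. We use this without further comment.

Define
\begin{align*}
\norm f_{Y_M}&=\norm f_{L^\infty L^2}+M^{-3/4}\norm f_{L^4L^\infty},\\
\norm F_{Y_M'}&=\inf\big\{\norm{F_1}_{L^1L^2}+M^{3/4}\norm{F_2}_{L^{4/3}L^1}:\ P_MF=P_M(F_1+F_2)\big\}.
\end{align*}
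Let $X^\sigma(J)$ be the space of $v$ such that $v_M\in C^1(J;L^2)$ for all $M$ and
\[
\norm v_{X^\sigma}=\sup_MM^\sigma\big(\norm{v_M}_{Y_M}+M^{-1}\norm{\partial_tv_M}_{Y_M}\big)<\infty.
\]
If $v\in X^\sigma$, then $\vec v\in C(J;\HH^s)$ for all $s<\sigma$. By interpolation, $\norm{v_M}_{L^{12}L^3}\lesssim M^{1/4-\sigma}\norm v_{X^\sigma}$, so $X^\sigma\subset L^{12}L^3$ for $\sigma>\frac14$.

We use the following frequency-localized Strichartz estimates:
\begin{equation}\label{str}
\begin{gathered}
\norm{e^{\pm it|\nabla|}f_M}_{Y_M}\lesssim\norm{f_M}_{L^2},\qquad
\norm{S(t-t_0)(u_0,u_1)}_{X^\sigma}\lesssim\norm{(u_0,u_1)}_{\HH^\sigma},\\
\norm{\I F}_{X^\sigma}\lesssim\sup_MM^{\sigma-1}\norm F_{Y_M'}.
\end{gathered}
\end{equation}
For $M\ge2$ they follow from the dispersive bound $\norm{e^{\pm it|\nabla|}P_M}_{L^1\to L^\infty}\lesssim M^{3/2}|t|^{-1/2}$, the Hardy--Littlewood--Sobolev inequality and a $TT^*$ argument. For $M=1$ they follow from Bernstein's inequality.

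\begin{Lemma}\label{multi}
Let $\frac14<\sigma\le\sigma_0<\frac12$ and $0<\eps\le\frac14(\frac12-\sigma_0)$. Let $f,g,h$ have norm at most $1$ in $X^\sigma(J)$. With constants depending only on $\sigma_0$,
\begin{align}
\norm{fgh}_{Y_M'}&\lesssim(\sigma-\tfrac14)^{-1}|J|^{1/2}M^{3/2-3\sigma},\label{tri}\\
\norm{\Xi_1fg}_{Y_M'}+\norm{\Xi_2f}_{Y_M'}+\norm{\Xi_3}_{Y_M'}&\lesssim\norm\Xi_\eps|J|^{1/2}M^{3/2-3\sigma}.\label{low}
\end{align}
If $f$ has only $O(1)$ nonzero dyadic pieces, the factor $(\sigma-\frac14)^{-1}$ can be omitted.
\end{Lemma}

\begin{proof}
Expand $fgh$ dyadically, and call the three frequencies $L_1\ge L_2\ge L_3$. Only terms with $L_1\gtrsim M$ contribute.

If $L_2\le M$, we put the highest factor in $L^\infty L^2$ and the other two in $L^4L^\infty$. The product then has $L^1L^2$ norm at most $|J|^{1/2}L_1^{-\sigma}(L_2L_3)^{3/4-\sigma}$. These terms sum to $O(|J|^{1/2}M^{3/2-3\sigma})$.

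If $L_2>M$, we put the two highest factors in $L^\infty L^2$ and the last in $L^4L^\infty$. Measuring the product in $L^{4/3}L^1$, we get the bound
\[
|J|^{1/2}M^{3/4}\Big(\frac{L_2}{L_1}\Big)^{\sigma}\Big(\frac{L_3}{L_2}\Big)^{3/4-\sigma}L_2^{3/4-3\sigma}.
\]
Summing in $L_1$, $L_3$ and then $L_2>M$ gives \eqref{tri}. If one of the three frequencies takes only $O(1)$ values, we use $L_2^{3/4-3\sigma}\le M^{3/4-3\sigma}$ and sum in the other two without loss.

For $\Xi_1fg$, call the frequencies of $f$ and $g$ again $L_1\ge L_2$. The same two choices of norms give $\norm\Xi_\eps|J|^{1/2}$ times
\[
\sum_{L_2\le M,\ L_1\ge L_2}(ML_1)^\eps L_1^{-\sigma}L_2^{3/4-\sigma}+M^{3/4}\sum_{L_1\ge L_2>M}L_1^{\eps-\sigma}L_2^{-\sigma}\lesssim M^{3/2-3\sigma}.
\]
Finally, $P_M(\Xi_2f)$ and $P_M\Xi_3$ are $O(\norm\Xi_\eps|J|M^\eps)$ in $L^1L^2$.
\end{proof}

\begin{Proposition}[Local well-posedness]\label{LWP}
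Let $\frac14<s<1$ and $(u_0,u_1)\in\HH^s$.
\begin{enumerate}
\item[(i)] If $|J|$ is small, depending only on $s$, $\Xi$ and an upper bound for $\norm{(u_0,u_1)}_{\HH^s}$, then \eqref{LSNLW} has a solution $v\in X^s(J)$. The pair $\vec v\in C(J;\HH^s)$ is a locally Lipschitz function of the data and of $\Xi$, the latter measured in $\norm\cdot_\eps$ for some $\eps=\eps(s)$.
\item[(ii)] For any $\sigma>\frac14$ and $|J|\le1$, there is at most one solution in $X^\sigma(J)$. It satisfies
\[
\norm v_{X^s}+\norm{\vec v}_{C(J;\HH^s)}\le C\big(1+\norm{(u_0,u_1)}_{\HH^s}+\norm v_{X^\sigma}\big)^C,\qquad C=C(s,\sigma,\Xi).
\]
\end{enumerate}
In particular, a solution can be continued as long as its $\HH^s$ norm stays bounded.
\end{Proposition}

\begin{proof}
Let $\frac14<\sigma<\frac12$. By \eqref{str} and Lemma \ref{multi}, $\I\NN$ maps $X^\sigma$ into $X^{3\sigma-1/2}\subset X^\sigma$. Its size and its Lipschitz constant on a ball are bounded by $|J|^{1/2}$ times a polynomial in the radius. This gives uniqueness.

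Choose $\sigma_*$ with $\frac13(s+\frac12)<\sigma_*<\min(s,\frac12)$. The contraction principle gives a solution in $X^{\sigma_*}$. Its Duhamel term lies in $X^{3\sigma_*-1/2}$, and $3\sigma_*-\frac12>s$. Applying the same estimates to differences proves (i). For (ii), note that the map $\sigma\mapsto3\sigma-\frac12$ triples $\sigma-\frac14$. So finitely many uses of the equation raise the regularity from $X^\sigma$ to $X^{\sigma_*}$, and one more gives the claim.
\end{proof}

\section{Global well-posedness for the localized equation}

The goal of this section is the following.

\begin{Proposition}\label{GWP}
Let $\frac14<s<1$, and let $\Xi$ be admissible on $[0,T]$ with $K(\Xi)<\infty$. For every $(u_0,u_1)\in\HH^s$, the solution of \eqref{LSNLW} with $t_0=0$ exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\norm{\vec v(t)}_{\HH^s}\le C\big(1+\norm{(u_0,u_1)}_{\HH^s}\big)^C,\qquad C=C(s,T,\Xi).
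\]
\end{Proposition}

We start with the estimate on which the proof rests. For $\omega\in S^1$, let $\omega^\perp$ be its rotation by $\pi/2$, and write $\partial_\omega^\perp=\omega^\perp\cdot\nabla$. For $F\ge0$ on $J\times\R^2$, let
\[
[F]_\omega=\sup_{c\in\R}\int_J\int_\R F\big(t,(t+c)\omega+y\omega^\perp\big)\dd y\dd t
\]
be the supremum of its integrals over the null planes $x\cdot\omega-t=c$. By Fubini's theorem,
\begin{equation}\label{fub}
\int_J\int_{\R^2}F(t,x)\,|\gamma(x\cdot\omega-t)|^2\dd x\dd t\le[F]_\omega\norm\gamma_{L^2(\R)}^2.
\end{equation}

\begin{Lemma}\label{key}
Let $V\ge0$ be bounded on $J\times\R^2$ and Lipschitz in $x$. Suppose that
\[
\big[\,|\partial_\omega^\perp V|^2+V^4\,\big]_\omega\le A\qquad\text{for every }\omega\in S^1.
\]
If $\hat f$ is supported in $M/2\le|\xi|\le2M$, then $\phi=e^{\pm it|\nabla|}f$ satisfies
\[
\int_J\int_{\R^2}V^3|\phi|^2\lesssim A\norm f_{L^2}^2,\qquad \norm{V\phi}_{L^2_{t,x}}\lesssim A^{1/3}\norm f_{L^2}.
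\]
\end{Lemma}

\begin{proof}
Since $|J|\le1$, the second bound follows from the first by H\"older's inequality. By conjugation, we may take $\phi=e^{-it|\nabla|}f$. Write $\omega_\alpha=(\cos\alpha,\sin\alpha)$. By density and a partition of unity, we may assume that $\hat f$ is smooth, and supported where $\alpha$ lies in the interior of an interval $\Theta$ of length $\frac12$. In polar coordinates,
\[
\phi(t,x)=\int_\Theta g(\alpha,x\cdot\omega_\alpha-t)\dd\alpha,\qquad g=\partial_yG,\qquad G(\alpha,y)=\frac{-i}{(2\pi)^2}\int_0^\infty e^{iry}\hat f(r\omega_\alpha)\dd r.
\]
By Plancherel's theorem,
\begin{equation}\label{planch}
\norm g_{L^2(\Theta\times\R)}^2\sim M\norm f_{L^2}^2,\qquad \norm G_{L^2(\Theta\times\R)}^2\sim M^{-1}\norm f_{L^2}^2.
\end{equation}
For $\alpha\in\Theta$, define
\[
\Phi(\alpha,t,x)=\mathrm{p.v.}\int_\Theta\frac{G(\beta,x\cdot\omega_\beta-t)}{\sin(\beta-\alpha)}\dd\beta.
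\]
The numerator is smooth and compactly supported in $\beta$, so we may differentiate in $x$ under the integral. Since $\omega_\alpha^\perp\cdot\omega_\beta=\sin(\beta-\alpha)$, we get
\[
\partial_{\omega_\alpha}^\perp\Phi(\alpha,t,x)=\phi(t,x)\qquad\text{for every }\alpha\in\Theta.
\]
The function $1/\sin y-1/y$ is bounded for $|y|\le\frac12$. Hence, by the $L^2$ boundedness of the Hilbert transform,
\[
\int_\Theta|\Phi(\alpha,t,x)|^2\dd\alpha\lesssim\int_\Theta|G(\beta,x\cdot\omega_\beta-t)|^2\dd\beta\qquad\text{for every }(t,x).
\]
Write $g_\alpha(t,x)=g(\alpha,x\cdot\omega_\alpha-t)$. As $V^4$ does not depend on $\alpha$, the last bound and \eqref{fub} give
\begin{equation}\label{two}
\int_\Theta\iint V^4|\Phi|^2\lesssim A\norm G_{L^2}^2,\qquad \int_\Theta\iint|\partial_{\omega_\alpha}^\perp V|^2|g_\alpha|^2\le A\norm g_{L^2}^2.
\end{equation}
Since $\partial_{\omega_\alpha}^\perp g_\alpha=0$, integration by parts yields
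\[
\iint V^3|\phi|^2=\int_\Theta\iint V^3\,\overline{g_\alpha}\,\partial_{\omega_\alpha}^\perp\Phi=-3\int_\Theta\iint\big(\overline{g_\alpha}\,\partial_{\omega_\alpha}^\perp V\big)\big(V^2\Phi\big).
\]
To justify this, insert a smooth cutoff to $|x|\le r$. By Cauchy--Schwarz and \eqref{two}, the term in which the cutoff is differentiated is $O(r^{-1}\norm V_{L^\infty}\,r^{1/2}\norm g_{L^2}A^{1/2}\norm G_{L^2})$, which vanishes as $r\to\infty$. The right-hand side above is $O(A\norm f_{L^2}^2)$ by Cauchy--Schwarz, \eqref{two} and \eqref{planch}.
\end{proof}

We now set up a continuity argument. Fix
\[
\theta=\min\big(\tfrac12(s-\tfrac14),\tfrac1{20}\big),\qquad\sigma=\tfrac14+\theta,\qquad\eps=\theta/8.
\]
Let $v\in X^s(J)$ solve \eqref{LSNLW}, let $R=1+\norm{\vec v(t_0)}_{\HH^s}$, and let $N$ be large. Implicit constants may depend on $s$ and $\Xi$, but not on $v$, $R$, $N$ or $J$. Put $P=P_{\le N}$ and $w=Pv$, and define
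\begin{gather*}
e=\tfrac12w_t^2+\tfrac12|\nabla w|^2+\tfrac14w^4,\qquad E(t)=\int e\dd x,\\
e_\omega=e+w_t\,\omega\cdot\nabla w=\tfrac12(w_t+\omega\cdot\nabla w)^2+\tfrac12(\partial_\omega^\perp w)^2+\tfrac14w^4.
\end{gather*}
Fix a Schwartz function $\chi\ge0$ on $\R$ with $\int\chi=1$ and $\operatorname{supp}\hat\chi\subset[-\frac1{32},\frac1{32}]$, and let $\chi_N(y)=N\chi(Ny)$. The first quantity to be controlled consists of the energy and its flux:
\[
\EE(J)=\sup_{t\in J}E(t)+\sup_{\omega,c}\int_J\int\chi_N(x\cdot\omega-t-c)\,e_\omega\dd x\dd t.
\]

For the second quantity, let $\kappa_L(x)=L^2\jap{Lx}^{-10}$, and introduce the weight
\[
V=\sum_{L\le N}V_L,\qquad V_L=\kappa_L*\big(|w|+N^{-1}|w_t|\big),
\]
where the convolution is in $x$. For $L\le N$ we have $\kappa_L*\kappa_N\lesssim\kappa_L$ and $\kappa_L(x)\lesssim\jap{N(x-y)}^{10}\kappa_L(y)$. Since $P_{\le L}$ has a Schwartz kernel, it follows that
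\begin{equation}\label{Vprop}
|P_{\le L}v|+N^{-1}|P_{\le L}v_t|\lesssim V\quad(L\le N),\qquad\kappa_N*V\lesssim V,\qquad\norm{VPf}_{L^2}\lesssim\norm{Vf}_{L^2}.
\end{equation}
Set $\Lambda=N^{1/2-\theta}\log^2N$ and $\beta_M=M^{-\sigma}\max(1,N/M)^{4/\theta}$, and define
\begin{gather*}
\norm f_{Z_M}=\norm f_{Y_M}+\Lambda^{-1}\norm{Vf}_{L^2_{t,x}},\qquad
\norm F_{Z_M'}=\inf_{G}\big(\norm{F-VG}_{Y_M'}+\Lambda\norm G_{L^2_{t,x}}\big),\\
\A(J)=\sup_M\beta_M^{-1}\big(\norm{v_M}_{Z_M}+M^{-1}\norm{\partial_tv_M}_{Z_M}\big).
\end{gather*}
In the next four lemmas we assume that
\begin{equation}\label{boot}
\EE(J)\le N^{3/2-3\theta},\qquad\A(J)\le1.
\end{equation}

\begin{Lemma}\label{weight}
We have $\norm V_{L^\infty}\lesssim N$, and $[\,|\partial_\omega^\perp V|^2+V^4\,]_\omega\lesssim\Lambda^3$ for every $\omega$.
\end{Lemma}

\begin{proof}
Let $D=\partial_t+\omega\cdot\nabla$. By Bernstein's inequality and \eqref{boot},
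\[
\norm w_{L^\infty}+N^{-1}\norm{w_t}_{L^\infty}\lesssim N^{7/8},\qquad\norm{Dw}_{L^\infty}\lesssim N^2.
\]
The first of these gives the bound on $\norm V_{L^\infty}$. The second gives $(N^{-1}Dw)^4\lesssim(Dw)^2$.

If $\hat f$ is supported in $|\xi|\le2N$, then $|\nabla f|\lesssim N\kappa_N*|f|$. Writing $w_t=Dw-\omega\cdot\nabla w$, we deduce that
\[
N^{-1}|w_t|\lesssim N^{-1}|Dw|+\kappa_N*|w|,\qquad N^{-1}|\partial_\omega^\perp w_t|\lesssim\kappa_N*\big(|Dw|+|\partial_\omega^\perp w|\big).
\]
Therefore, by Jensen's inequality, $|\partial_\omega^\perp V_L|^2+V_L^4\lesssim\kappa_L*e_\omega$.

The integral of $\kappa_L*e_\omega$ over the plane $x\cdot\omega-t=c$ is a constant multiple of $\iint k_L(x\cdot\omega-t-c)e_\omega$, where $k_L(y)=L\jap{Ly}^{-9}$. Since $k_L\lesssim k_L*\chi_N$ for $L\le N$, this is $O(\EE(J))$. Summing over the $O(\log N)$ values of $L$, we get
\[
[\,|\partial_\omega^\perp V|^2+V^4\,]_\omega\lesssim\EE(J)\log^4N\le\Lambda^3.\qedhere
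\]
\end{proof}

\begin{Lemma}\label{linear}
Let $M\ge N^{1-\theta}$ and $f=S(t-t_0)(f_0,f_1)+\I F$. Then
\[
\norm{f_M}_{Z_M}+M^{-1}\norm{\partial_tf_M}_{Z_M}\lesssim\norm{P_Mf_0}_{L^2}+M^{-1}\norm{P_Mf_1}_{L^2}+M^{-1}\log M\,\norm F_{Z_M'}.
\]
\end{Lemma}

\begin{proof}
Let $U(t)=e^{\pm it|\nabla|}$. By \eqref{str} and Lemmas \ref{key} and \ref{weight}, $\norm{U(t)g}_{Z_M}\lesssim\norm g_{L^2}$ whenever $\hat g$ is supported in $M/2\le|\xi|\le2M$. This handles the data. By Minkowski's inequality, it also handles sources in $L^1L^2$.

It remains to estimate $\int_{t_0}^tU(t-t')P_MF(t')\dd t'$ in two cases. For an interval $I\subset J$, set $\nu(I)=M^{3/4}\norm F_{L^{4/3}(I;L^1)}$ in the first case. In the second case $F=VG$, and we set $\nu(I)=\Lambda\norm G_{L^2(I;L^2)}$. In both cases, $\sum\nu(I)^2\le\nu(J)^2$ for disjoint intervals. By duality,
\[
\Big\|\int_IU(-t')P_MF(t')\dd t'\Big\|_{L^2}\lesssim\nu(I).
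\]
Moreover, if $|I|\le M^{-2}$, then $\norm{P_MF}_{L^1(I;L^2)}\lesssim\nu(I)$. This follows from H\"older's inequality, together with Bernstein's inequality in the first case and $\norm V_{L^\infty}\lesssim N$ in the second.

We now decompose dyadically in time, as in the Christ--Kiselev lemma \cite{CK}. Bisect $J$ repeatedly, $2\log_2M$ times. The triangle $\{t'<t\}$ is the union of the squares $\{t'\in I^-,\,t\in I^+\}$, where $I^-$ and $I^+$ are the left and right halves of a bisected interval, and of the triangles over the final intervals $I$. By the bounds above, a square contributes $O(\nu(I^-))$ to the $Z_M$ norm on $I^+$. A final triangle contributes $O(\nu(I))$ to the $Z_M$ norm on $I$. All time exponents in $Z_M$ are at least $2$. So each generation of squares contributes $O(\nu(J))$ in total, and so does the family of final triangles.
\end{proof}

For the nonlinear estimates, we write $v=l+h$ and $w=l+m$, where
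\[
l=P_{\le N/64}v,\qquad h=\sum_{L\ge N/32}v_L,\qquad m=\sum_{N/32\le L\le N}v_L.
\]
The function $\hat l$ is supported in $|\xi|\le N/32$. By \eqref{Vprop},
\begin{equation}\label{pointwise}
|l|+|m|\lesssim V,\qquad|l_t|+|m_t|\lesssim NV.
\end{equation}
Also $\norm l_{L^4}^4\lesssim E$. By \eqref{boot}, $\norm h_{X^\sigma}\lesssim1$, and for $L\ge N/32$,
\begin{equation}\label{hi}
\norm{v_L}_{L^\infty L^2}\lesssim L^{-\sigma},\qquad\norm{v_L}_{L^2L^\infty}\lesssim L^{3/4-\sigma},\qquad\norm{Vv_L}_{L^2_{t,x}}\lesssim\Lambda L^{-\sigma}.
\end{equation}

\begin{Lemma}\label{improveA}
We have $\A(J)\lesssim RN^{-\theta/4}$.
\end{Lemma}

\begin{proof}
First let $M<N^{1-\theta}$, so that $\beta_M\ge N^3$. The energy bound gives $\norm{w_t}_{L^\infty L^2}\lesssim N$, and hence $\norm w_{L^\infty L^2}\lesssim RN$. By Bernstein's inequality and $\norm V_{L^\infty}\lesssim N$, the $Z_M$ norms of $v_M$ and $\partial_tv_M$ are $O(RN^2)$. This is acceptable.

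Now let $M\ge N^{1-\theta}$ and $M_*=\max(M,N)$. We claim that
\begin{equation}\label{source}
\norm{\NN(v)}_{Z_M'}\lesssim\Lambda^2\beta_M+M_*^{3/4-3\theta/2+\eps}.
\end{equation}
Expand
\[
\NN(v)=\NN(h)+l^3+3l^2h+3lh^2+2\Xi_1lh+\Xi_1l^2+\Xi_2l.
\]
\begin{itemize}
\item By Lemma \ref{multi}, $\norm{\NN(h)}_{Y_M'}\lesssim M^{3/4-3\theta}$.
\item Let $l_0=P_{\le\min(M/16,\,N/64)}v$. Then $P_M(l_0^3)=0$, and by \eqref{Vprop},
\[
|l^3-l_0^3|\lesssim V^2\sum_{L>M/16}|v_L|.
\]
Similarly, for $L\ge N/32$ we have $|l^2v_L|\lesssim V^2|v_L|$, and $P_M(l^2v_L)=0$ unless $L\ge M/16$. Hence
\[
\norm{l^3+3l^2h}_{Z_M'}\lesssim\Lambda\sum_{L\ge M/16}\norm{Vv_L}_{L^2_{t,x}}\le\Lambda^2\sum_{L\ge M/16}\beta_L\lesssim\Lambda^2\beta_M.
\]
\item Consider $lv_{L_1}v_{L_2}$ with $L_1\ge L_2\ge N/32$. It contributes only if $L_1\gtrsim M$. We put $lv_{L_1}$ in $L^2_{t,x}$. If $L_2\le M$, we put $v_{L_2}$ in $L^2L^\infty$, and otherwise in $L^\infty L^2$. By \eqref{hi},
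\[
\norm{lh^2}_{Y_M'}\lesssim\Lambda\sum_{L_2\le M\lesssim L_1}L_1^{-\sigma}L_2^{3/4-\sigma}+\Lambda M^{3/4}\sum_{L_1\ge L_2>M}(L_1L_2)^{-\sigma}\lesssim\Lambda M^{1/4-2\theta}.
\]
\item In $L^1L^2$, the term $P_M(\Xi_1lh)$ is bounded by $\sum_L(ML)^\eps\Lambda L^{-\sigma}\lesssim\Lambda M^\eps$. The terms $P_M(\Xi_1l^2)$ and $P_M(\Xi_2l)$ are bounded by $M_*^\eps(1+\norm l_{L^\infty L^4}^2)\lesssim M_*^\eps N^{3/4-3\theta/2}$.
\end{itemize}
This proves \eqref{source}. Since $M\beta_M\ge M_*^{3/4-\theta}$ and $s\ge\sigma+\theta$, Lemma \ref{linear} bounds the $M$-th term in $\A(J)$ by a constant times
\[
RM^{-\theta}+\big(\Lambda^2M^{-1}+M_*^{-\theta/2+\eps}\big)\log M\lesssim RN^{-\theta/4}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{improveE}
There is $\tau\in(0,1]$, depending only on $\theta$ and $K(\Xi)$, such that $\EE(J)\lesssim R^4N^{3/2-7\theta/2}$ whenever $|J|\le\tau$.
\end{Lemma}

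\begin{proof}
The function $w$ is smooth in $x$ and solves $w_{tt}-\Delta w+w^3=-\mathcal R$, where
\[
\mathcal R=\big(P(v^3)-w^3\big)+P(\Xi_1v^2+\Xi_2v+\Xi_3).
\]
Thus $\partial_te-\operatorname{div}(w_t\nabla w)=-w_t\mathcal R$. We multiply this by either
\[
a=1\qquad\text{or}\qquad a(t,x)=\int_{-\infty}^{x\cdot\omega-t-c}\chi_N(y)\dd y,
\]
and set $a'=0$ or $a'=\chi_N(x\cdot\omega-t-c)$ accordingly. For $t\in J$, we obtain
\begin{equation}\label{flux}
\int ae\dd x\,\Big|_{t_0}^t+\int_{t_0}^t\!\int a'e_\omega=-\int_{t_0}^t\!\int aw_t\mathcal R.
\end{equation}
In both cases $0\le a\le1$, and the spatial Fourier support of $a$ lies in $|\xi|\le N/32$. Let $\mu(t)=\norm{P_{\le4N}\Xi_1(t)}_{L^\infty}$. We claim that, for an absolute constant $C_0$,
\begin{equation}\label{error}
\Big|\int_{t_0}^t\!\int aw_t\mathcal R\Big|\le C_0\int_{t_0}^t\mu E+CN^{3/2-4\theta}\log^4N.
\end{equation}

We begin with $P(v^3)-w^3$, and split $w_t=l_t+m_t$. The frequencies of $al_t$ are at most $N/16$, so $P(al_t)=al_t$. The frequencies of $al_tl^2$ are at most $N/8$, so this function is orthogonal to $v-w=h-m$. Therefore
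\[
\int al_t\big(P(v^3)-w^3\big)\dd x=\int al_t\,(h-m)\,(v^2+vw+w^2-3l^2)\dd x.
\]
By \eqref{pointwise}, the last integrand is bounded by a constant times
\[
NV(V+|h|)(|h|+|m|)^2\lesssim N\big(V^2h^2+V^2m^2+V|h|^3\big).
\]
Next, since $P(l^3)=l^3$,
\[
\int am_t\big(P(v^3)-w^3\big)\dd x=\int P(am_t)(v^3-l^3)\dd x-\int am_t(w^3-l^3)\dd x.
\]
Here $|v^3-l^3|\lesssim V^2|h|+|h|^3$ and $|w^3-l^3|\lesssim V^2|m|$. By \eqref{Vprop} and \eqref{pointwise}, we have $|P(am_t)|\lesssim NV$ and $\norm{VP(am_t)}_{L^2}\lesssim\norm{Vm_t}_{L^2}$. So the total contribution of $P(v^3)-w^3$ is at most a constant times
\begin{equation}\label{comm}
N\big(\norm{Vh}_{L^2_{t,x}}+\norm{Vm}_{L^2_{t,x}}+N^{-1}\norm{Vm_t}_{L^2_{t,x}}\big)^2+N\iint V|h|^3.
\end{equation}
By \eqref{boot}, the expression in parentheses is $O(\Lambda N^{-\sigma})$. By \eqref{hi},
\[
\iint V|v_L|^3\le\norm{Vv_L}_{L^2_{t,x}}\norm{v_L}_{L^\infty L^2}\norm{v_L}_{L^2L^\infty}\lesssim\Lambda L^{-3\theta}.
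\]
The triangle inequality in $L^3(V\dd x\dd t)$ then gives $\iint V|h|^3\lesssim\Lambda N^{-3\theta}$. Hence \eqref{comm} is
\[
O\big(\Lambda^2N^{1-2\sigma}+\Lambda N^{1-3\theta}\big)=O\big(N^{3/2-4\theta}\log^4N\big).
\]

We turn to the terms containing $\Xi$. They are paired with $g=P(aw_t)$, which has frequencies at most $2N$ and satisfies $|g|\lesssim NV$ and $\norm g_{L^2}\lesssim E^{1/2}\le N^{3/4}$. The main term is
\[
\Big|\int g\,l^2\,\Xi_1\dd x\Big|=\Big|\int g\,l^2\,P_{\le4N}\Xi_1\dd x\Big|\le C_0\mu E.
\]
For the others, \eqref{hi} gives, with all dyadic sums restricted to frequencies $\ge N/32$,
\begin{align*}
\Big|\iint g\,\Xi_1lh\Big|&\lesssim N^{3/4}\Lambda\sum_LL^{\eps-\sigma}\lesssim N,\\
\Big|\iint g\,\Xi_1h^2\Big|&\lesssim N\Lambda\sum_{L_1\ge L_2}L_1^{\eps-\sigma}L_2^{-\sigma}\lesssim N,\\
\Big|\iint g\,(\Xi_2v+\Xi_3)\Big|&\lesssim N^{3/4}\Big(N^\eps\norm l_{L^\infty L^4}+\sum_LL^{\eps-\sigma}+N^\eps\Big)\lesssim N^{5/4}.
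\end{align*}
As $\theta\le\frac1{20}$, this proves \eqref{error}.

By Bernstein's inequality, $E(t_0)\lesssim R^2N^{3/2-4\theta}+R^4N^{1-8\theta}$. Choose $\tau$ with $C_0\tau^{1/2}K(\Xi)\le\theta/4$, so that $C_0\int_J\mu\le\frac\theta4\log(4N)$. Using \eqref{flux} with $a=1$, \eqref{error} and Gronwall's inequality, we get
\[
\sup_JE\lesssim R^4N^{3/2-15\theta/4}\log^4N.
\]
Using \eqref{flux} and \eqref{error} with the second choice of $a$, we get the same bound for the flux, with one more factor of $\log N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{GWP}]
Let $t_0$ be a time at which the solution exists, and take $N\sim C_1R^{8/\theta}$ with $C_1=C_1(s,\Xi)$ large. Consider $J=[t_0,t_1]$, where $t_1\le t_0+\tau$ lies in the interval of existence.

Both $\EE(J)$ and $\A(J)$ are continuous in $t_1$. For $\A$, note that each term in the supremum is continuous. Moreover, since $v\in X^s$ and $V$ is bounded, the $M$-th term is $O_{v,N}(M^{-\theta})$, locally uniformly in $t_1$.

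For $t_1=t_0$, the inequalities \eqref{boot} hold with an extra factor $\frac12$ on the right, by the choice of $N$. By Lemmas \ref{improveA} and \ref{improveE}, whenever they hold, they hold with this extra factor. So they hold for all such $t_1$, and in particular $\norm v_{X^\sigma(J)}\le N^{4/\theta}$.

Proposition \ref{LWP}(ii) now gives $\sup_J\norm{\vec v}_{\HH^s}\le CR^C$, uniformly in $t_1$. Thus the solution extends to $[t_0,t_0+\tau]\cap[0,T]$ with the same bound. Since $\tau$ does not depend on $R$, we reach $T$ in $\lceil T/\tau\rceil$ steps.
\end{proof}

\section{Removal of the cutoff}

We call $\Xi$ \emph{locally admissible} if $\zeta\Xi$ is admissible for every $\zeta\in C_c^\infty(\R^2)$. Multiplication by $\zeta$ preserves Besov spaces, so admissible triples are locally admissible. In this section, a \emph{solution} is a distributional solution of $v_{tt}-\Delta v+\NN(v)=0$ on $[0,T]\times\R^2$ which satisfies \eqref{class} for some $s>\frac14$, with $\Xi$ locally admissible. Since $X^\sigma\subset L^{12}L^3$, this includes the solutions constructed above.

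\begin{Lemma}\label{reg}
If $v$ is a solution, there is $\sigma>\frac14$ such that $\zeta v\in X^\sigma(J)$ for all $\zeta\in C_c^\infty(\R^2)$ and $|J|\le1$.
\end{Lemma}

\begin{proof}
We may assume that $s<\frac12$. Let $\eps>0$ be small, depending on $s$. We have
\[
(\partial_t^2-\Delta)(\zeta v)=-\zeta\NN(v)-2\nabla\zeta\cdot\nabla v-v\Delta\zeta.
\]
The last two terms lie in $L^\infty H^{s-1}$, so their $Y_M'$ norm is $O(M^{1-s})$. In $\zeta\NN(v)$ we may replace $v$ by $\tilde\zeta v$, where $\tilde\zeta\in C_c^\infty$ equals $1$ near $\operatorname{supp}\zeta$. Measuring $\zeta v^3$ and $P_M(\zeta\Xi_1v^2)$ in $L^{4/3}L^1$, and the other terms in $L^1L^2$, we find $\norm{\zeta\NN(v)}_{Y_M'}\lesssim M^{3/4+\eps}$. By \eqref{str} and \eqref{class}, for every $\zeta$,
\[
\norm{P_M(\zeta v)}_{L^4L^\infty}\lesssim M^{1/2+\eps},\qquad\norm{P_M(\zeta v)}_{L^\infty L^2}\lesssim M^{-s}.
\]
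Now repeat the proof of Lemma \ref{multi} with these two bounds. The two parts of the cubic term are $O(M^{1-s+2\eps})$ and $O(M^{5/4-2s+\eps})$, and the terms containing $\Xi$ are smaller. Hence $\norm{\zeta\NN(v)}_{Y_M'}\lesssim M^{1-s+2\eps}$, and $\zeta v\in X^{s-2\eps}$ by \eqref{str}.
\end{proof}

\begin{Proposition}[Finite speed of propagation]\label{speed}
Let $v,\tilde v$ be solutions with coefficients $\Xi,\tilde\Xi$. Suppose that their initial data agree on the ball $B(x_0,r)$, and that $\Xi=\tilde\Xi$ on $[0,T]\times B(x_0,r)$. Then $v=\tilde v$ on $\Gamma=\{0\le t\le T,\ |x-x_0|<r-t\}$.
\end{Proposition}

\begin{proof}
Take $\zeta\in C_c^\infty$ equal to $1$ on $B(x_0,r)$, and let $f=\zeta v$, $\tilde f=\zeta\tilde v$ and $d=f-\tilde f$. By Lemma \ref{reg}, these lie in $X^\sigma(J)$ for some $\sigma\in(\frac14,\frac12)$. Consider the local linear operator
\[
\mathcal Lg=(f^2+f\tilde f+\tilde f^2)g+\zeta\Xi_1(f+\tilde f)g+\zeta\Xi_2g.
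\]
Let $J=[0,t_1]$. The function $d+\I\mathcal Ld$ solves the free wave equation in $\Gamma$ with zero data on its base, so it vanishes in $\Gamma$. By Lemma \ref{multi}, $\I\mathcal L$ has norm at most $\frac12$ on $X^\sigma(J)$ if $|J|$ is small. It also preserves the closed subspace of functions that vanish in $\Gamma$. Hence
\[
d=\sum_{j\ge0}(-\I\mathcal L)^j(d+\I\mathcal Ld)
\]
vanishes in $\Gamma$ for $t\in J$. The required smallness of $|J|$ is uniform on $[0,T]$, so we can iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\rho_n\in C_c^\infty(\R^2)$ equal to $1$ on $B(0,n)$. Almost surely, the conclusion of Proposition \ref{noise} holds for all $\rho_n$ and all $T\in\mathbb N$. We work on this event, on which the coefficients of \eqref{veq} are locally admissible.

By Proposition \ref{GWP}, the equation \eqref{LSNLW} with coefficients $\Xi^{\rho_n}$ and data $\rho_n(u_0,u_1)$ has a global solution $v_n$. By Proposition \ref{speed}, $v_n=v_{n'}$ on $\{|x|<n-t\}$ for $n'\ge n$. So $v=\lim v_n$ is a global solution of \eqref{veq} satisfying \eqref{class}. Uniqueness follows from Proposition \ref{speed}.

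Iterating Proposition \ref{LWP}(i), with the bound of Proposition \ref{GWP}, shows that $\vec v_n\in C([0,T];\HH^s)$ is continuous in the data. This gives the continuity of $\vec v$. In the same way $\vec v_n$ is continuous in $\Xi^{\rho_n}$, so $v$ is a random variable.

For $\T^2$, we lift the data and the coefficients to $\R^2$. The resulting solution is periodic by uniqueness. For the equation without noise, we take $\Xi=0$.
\end{proof}

\section{Ill-posedness for $s\le\frac14$}

Let $q\to\infty$ through powers of $2$, and set
\[
\delta=q^{-2},\qquad\lambda=q^7,\qquad n=q^{10}=\delta^{-5},\qquad L=2^n,\qquad\sigma=\tfrac14+\tfrac1n.
\]
We work on $J=[0,1]$, and all constants are independent of $q$. Fix an even function $\hat f\in C_c^\infty(\R^2)$ with $\hat f\ge0$, supported in $\{\frac12\le|\eta_1|\le4,\ |\eta_2|\le2\}$ and equal to $1$ on $\{1\le|\eta_1|\le3,\ |\eta_2|\le1\}$. Then $f$ is real, and $\int f^3>0$ because $(\hat f*\hat f*\hat f)(0)>0$. Define
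\begin{gather*}
z(t,x)=\delta L^{1/2}Z\big(t,L(x_1-t),L^{1/2}x_2\big),\qquad\hat Z(t,\eta)=e^{-it\Omega(\eta)}\hat f(\eta),\\
\Omega(\eta)=\operatorname{sgn}(\eta_1)(L^2\eta_1^2+L\eta_2^2)^{1/2}-L\eta_1=\frac{\eta_2^2}{\eta_1\big(1+\sqrt{1+\eta_2^2/(L\eta_1^2)}\big)}.
\end{gather*}
Then $z$ is a real free wave with frequencies $|\xi|\sim L$ and $\norm{z(t)}_{L^2}\sim\delta L^{-1/4}$. Since $L^{1/n}=2$, we have $\norm z_{X^\sigma}\lesssim\delta$.

All derivatives of $\Omega$ are bounded on $\operatorname{supp}\hat f$ uniformly in $L$, so $Z$ and $Z_t$ are bounded in the Schwartz class. Let $y=\I(z^3)$. The kernel of $\sin(t|\nabla|)/|\nabla|$ is nonnegative, has mass $t$, and is supported in $|x|\le t$. Therefore, for $t\in J$,
\begin{equation}\label{tails}
\norm{z(t)}_{L^1}\lesssim L^{-1},\qquad\norm{y(t)}_{L^1}\lesssim\delta^3,\qquad\big\||z(t)|+|y(t)|\big\|_{(L^1\cap L^2)(|x|\ge4)}\lesssim L^{-10}.
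\end{equation}

\begin{Lemma}\label{iterate}
There are constants $t_*\in(0,1)$ and $c,C>0$ such that
\[
\int y(t_*)\dd x\ge c\delta^3,\qquad\norm{P_My(t_*)}_{L^2}\ge c\delta^3M^{-1/4}\quad\text{for }C\le M\le cL.
\]
\end{Lemma}

\begin{proof}
We have $\widehat{z^3}(t,\xi)=\delta^3e^{-it\xi_1}b(t,\eta)$, where $b=\widehat{Z^3}$ and $\eta=(\xi_1/L,\xi_2/L^{1/2})$. The function $b$ is Lipschitz uniformly in $L$, and $b(0,0)=\int f^3>0$. For small $t_*$, the first claim follows from $\int y(t_*)=\delta^3\int_0^{t_*}(t_*-t)b(t,0)\dd t$. Moreover,
\[
\hat y(t_*,\xi)=\frac{\delta^3}{2i|\xi|}\Big(e^{it_*|\xi|}\int_0^{t_*}e^{-it(|\xi|+\xi_1)}b\dd t-e^{-it_*|\xi|}\int_0^{t_*}e^{it(|\xi|-\xi_1)}b\dd t\Big).
\]
Suppose that $C'\le\xi_1\le c'L$ and $|\xi_2|\le\xi_1^{1/2}$. Then $0\le|\xi|-\xi_1\le\frac12$ and $|\eta|\lesssim\sqrt{c'}$. If $t_*$ and $c'$ are small, the second integral has modulus at least $\frac12t_*b(0,0)$. The first is $O(1/\xi_1)$, by integration by parts. So for $C'$ large, $|\hat y(t_*,\xi)|\gtrsim\delta^3/|\xi|$ in this region. The part of the region where the symbol of $P_M$ exceeds $\frac12$ has area $\sim M^{3/2}$, which gives the second claim.
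\end{proof}

Fix $\zeta\in C_c^\infty(B)$ equal to $1$ on $B(0,\frac12)$, and let $(\phi_0,\phi_1)=\zeta\vec z(0)$. This pair differs from $\vec z(0)$ by $O(L^{-10})$ in $\HH^1$.

\begin{Lemma}\label{approx}
Let $\eps=\frac1{100}$, and let $\tilde\Xi$ be admissible on $J$ with $\norm{\tilde\Xi}_\eps\lesssim\lambda^{\eps-1}$. For large $q$, the equation \eqref{LSNLW} with coefficients $\tilde\Xi$ and data $(\phi_0,\phi_1)$ has a solution $U=z-y+r$ on $J$ with $\norm r_{X^\sigma}\lesssim q^{-1/2}\delta^3$.
\end{Lemma}

\begin{proof}
We solve for $p=U-z$ in the ball $\norm p_{X^\sigma}\le C_1\delta^3$, using \eqref{str} and Lemma \ref{multi} with $\sigma_0=\frac13$. The factor $(\sigma-\frac14)^{-1}=n$ is absent from all terms containing $z$. So, in $X^\sigma$,
\[
\norm{\I(z^3)}\lesssim\delta^3,\qquad\norm{\I(3z^2p+3zp^2)}\lesssim\delta^5,\qquad\norm{\I(p^3)}\lesssim n\delta^9=\delta^4.
\]
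The terms containing $\tilde\Xi$ are $O(\lambda^{\eps-1})=O(q^{-1/2}\delta^3)$, and the error in the data is $O(L^{-10})$. The Lipschitz constant of the fixed point map is $O(\delta^2+n\delta^6+\lambda^{\eps-1})$, which tends to $0$. Thus, for $C_1$ fixed and large and $q$ large, the map is a contraction of the ball. The same bounds give the estimate for $r=p+y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}]
We work on the event used in Section 5, and let $\Xi=\Xi^{\rho_3}$. For $x_0\in B$, the change of variables $U(t,x)=\lambda^{-1}v(t/\lambda,x_0+x/\lambda)$ replaces $\Xi_j$ by
\[
\tilde\Xi_j(t,x)=\lambda^{-j}\Xi_j(t/\lambda,x_0+x/\lambda).
\]
We have $\norm{\tilde\Xi}_\eps\le\lambda^{\eps-1}\norm\Xi_\eps$, so Lemma \ref{approx} applies, uniformly in $x_0$. Let $t_q=t_*/\lambda$ and $\vec\phi_q(x)=(\lambda\phi_0(\lambda x),\lambda^2\phi_1(\lambda x))$. For $0\le s\le\frac14$,
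\begin{equation}\label{data}
\norm{\vec\phi_q}_{\HH^s}\lesssim\lambda^s\delta L^{s-1/4}+\lambda^2L^{-10}.
\end{equation}

\emph{The case $s=\frac14$.} We take $\vec\phi_q$ as data. By \eqref{data}, its $\HH^{1/4}$ norm is $O(q^{-1/4})$. Let $v$ be the corresponding solution of \eqref{veq}. By Proposition \ref{speed}, $v(t_q,x)=\lambda U(t_*,\lambda x)$ on $B$, with $U$ as in Lemma \ref{approx}.

Let $\zeta_\lambda=\zeta(\cdot/\lambda)$. Multiplication by $\zeta_\lambda$ is bounded on $L^2$ and on $H^1$ uniformly in $\lambda$, and hence on the Besov space $B^{1/4}_{2,\infty}$. So $\norm{P_M(\zeta_\lambda r(t_*))}_{L^2}\lesssim q^{-1/2}\delta^3M^{-1/4}$. Also $P_Mz=0$ for $M\ll L$. Together with \eqref{tails} and Lemma \ref{iterate}, this gives
\[
\norm{P_M(\zeta_\lambda U(t_*))}_{L^2}\gtrsim\delta^3M^{-1/4}
\]
for $\sim n$ dyadic values of $M$. Therefore
\[
\norm{v(t_q)}_{H^{1/4}(B)}\gtrsim\norm{\zeta v(t_q)}_{\dot H^{1/4}}=\lambda^{1/4}\norm{\zeta_\lambda U(t_*)}_{\dot H^{1/4}}\gtrsim\lambda^{1/4}\delta^3n^{1/2}=q^{3/4}.
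\]

\emph{The case $s<\frac14$.} We take as data $\sum_j\vec\phi_q(\cdot-x_j)$, where $x_j$ runs over the set $\frac{10}\lambda\Z^2\cap B(0,\frac34)$. There are $O(\lambda^2)$ terms, and $L$ grows faster than any power of $q$. So by \eqref{data}, these data tend to $0$ in $\HH^s$ for every $s<\frac14$.

Let $Q=[-5,5]^2$ and $Q_j=x_j+\lambda^{-1}Q$. By Proposition \ref{speed}, the solution $v(t_q)$ agrees on $Q_j$ with the solution generated by the $j$-th term alone. By \eqref{tails} and Lemmas \ref{iterate} and \ref{approx}, we have $\int_QU(t_*)\le-\frac c2\delta^3$ and $\int_Q|U(t_*)|\lesssim\delta^3$. Hence, uniformly in $j$,
\[
\int_{Q_j}v(t_q)\le-\frac c2\lambda^{-1}\delta^3,\qquad\int_{Q_j}|v(t_q)|\lesssim\lambda^{-1}\delta^3.
\]
Let $\phi\ge0$ be a nonzero test function supported in $B(0,\frac12)$. Its oscillation on each $Q_j$ is $O(\lambda^{-1})$, so
\[
\int\phi\,v(t_q)\dd x\le-\frac c2\lambda^{-1}\delta^3\sum_j\phi(x_j)+O(\delta^3)\le-c'\lambda\delta^3=-c'q.
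\]
Thus $v(t_q)$ is unbounded in $\mathcal D'(B)$, and $\norm{v(t_q)}_{H^s(B)}\to\infty$.

Both arguments apply when $\Xi=0$. By Proposition \ref{speed}, they also apply on $\T^2=(\R/2\pi\Z)^2$, after periodising the data.
\end{proof}

\end{document}
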